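\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,textwidth=153mm,textheight=235mm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\rank}{\operatorname{rank}}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
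\numberwithin{equation}{section}
\title[Rank-three twists of the Fermat cubic]{Rank-three twists of the Fermat
cubic with prescribed elementary abelian $3$-primary Tate--Shafarevich group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every $m\ge0$ we show that $\gg_m X^{1/6}/(\log X)^{11}$ squarefree
integers $k\le X$ give a curve $E_k\colon x^3+y^3=k$ of rank exactly three
over $\Q$ with $\Sha(E_k/\Q)[3^\infty]\simeq(\Z/3\Z)^{2m}$. At rank two we
obtain $\gg_m X^{1/3}/(\log X)^5$ parameters, which improves the count of
Wu and Zhu. The three points come from a binary form of degree twelve with
ten linear factors and one Gaussian norm factor. We make each factor, up to
a constant, a product of two primes, and we prescribe the Frobenius classes
of the primes in the linear factors. This determines the isogeny Selmer
groups and realizes any given Cassels--Tate matrix.
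\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
For a positive cube-free integer $k$, let $E_k$ be the elliptic curve
$x^3+y^3=kz^3$. Which ranks and which groups $\Sha(E_k/\Q)[3^\infty]$
occur together infinitely often? The $3$-torsion of $\Sha(E_k/\Q)$ is
unbounded by a theorem of Cassels \cite{Cas}. Stewart and Top \cite{ST}
found $\gg X^{1/3}$ parameters up to $X$ with rank at least two, and
$\gg X^{1/6}$ with rank at least three. Wu and Zhu \cite{WZ} recently
showed that, for each $m$, there are $\gg X^{1/3}/(\log X)^6$ parameters
with rank exactly two and $3$-primary group $(\Z/3\Z)^{2m}$. We prove the
corresponding theorem at rank three, and we sharpen their count at rank two.

\begin{mainresult}\label{thm:main}
Let $r\in\{2,3\}$ and $m\ge0$, and let $D=q_1\cdots q_{2m}$ be a product of
distinct primes congruent to $-1$ modulo nine. Let $\mathcal K_r(D)$ be the
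set of positive squarefree multiples $k$ of $D$ with $k\equiv(-1)^r\pmod9$
and
\[
 \rank E_k(\Q)=r,\qquad \Sha(E_k/\Q)[3^\infty]\simeq(\Z/3\Z)^{2m}.
\]
Then, once $X$ is large enough in terms of $D$,
\[
 \#\{k\le X:k\in\mathcal K_r(D)\}\gg_D
 \begin{cases}
  X^{1/3}/(\log X)^{5},&r=2,\\
  X^{1/6}/(\log X)^{11},&r=3.
 \end{cases}
\]
\end{mainresult}

A finite $3$-primary Tate--Shafarevich group has square order, so every
possible finite elementary abelian group occurs at rank three. We know of no
earlier proof that infinitely many elliptic curves over $\Q$ with a common
$j$-invariant have rank exactly three. The powers of $X$ agree with those of
Stewart and Top. The theorem is unconditional, but the threshold for $X$ is
ineffective.

Wu and Zhu ask for all the finite groups that occur at rank two. We do not
settle that question, since we produce no element of order nine at either
rank. Our analytic input controls the Frobenius class of each prime
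separately, and we draw no information from it about the higher pairings.

\subsection*{Prescribing the pairing}
Let $\phi\colon E_k\to A_k$ be the $3$-isogeny to
$A_k\colon V^2=U^3+16k^2$, and put $U_k=\Sel_\phi(E_k/\Q)$ and
$V_k=\Sel_{\widehat\phi}(A_k/\Q)$. The Cassels--Tate pairing pulls back to an
alternating $\F_3$-valued form $\Theta_k$ on
$U_k\subset\Q^\times/\Q^{\times3}$. Theorem~\ref{thm:main} follows from the
nondegenerate case of the next result.

\begin{mainresult}\label{thm:realization}
Let $r$ and $D$ be as in Theorem~\ref{thm:main}, and let $B$ be an
alternating $2m\times2m$ matrix over $\F_3$. The lower bound of that theorem
holds for the number of positive squarefree multiples $k\le X$ of $D$, with
$k\equiv(-1)^r\pmod9$, such that
\[
 V_k=0,\qquad U_k=W_k\oplus\langle[q_1],\ldots,[q_{2m}]\rangle,\qquad
 \Theta_k([q_j],[q_l])=B_{jl},
\]
where $W_k$ has dimension $r+1$ and consists of Kummer classes of points of
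$A_k(\Q)$.
\end{mainresult}

\subsection*{The construction and earlier work}
For $r=3$ the parameter $k$ is, up to a cube, a value of
\begin{equation}\label{eq:F3}
 F_3(x,y)=xy\,(y^2+35^2x^2)\prod_{c\in\{7,25,49,175\}}(y^2-c^2x^2).
\end{equation}
This form carries three independent points and has only one nonlinear
factor. From \cite{WZ} we take the overall plan: the classes $[q_j]$ stay in
the Selmer group, and their pairing is read from Frobenius elements in a
fixed field. The descent matrix goes back to Elkies and Rogers \cite{ER},
and the comparison of pairings to Koymans and Smith
\cite[Proposition~4.1]{KS}. We also insert auxiliary primes to remove
unwanted Selmer classes, in the spirit of Koymans and Pagano \cite{KP}. Here
they make the descent independent of the cubic symbols among the moving
primes.

The quadratic factor rules out the prime-values theorem \cite{FT} used in
\cite{WZ}. Achenjang and Woo \cite{AW}, extending Green and Sawhney
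\cite{GS}, count prime values of linear forms and one quadratic form, but
their theorem has no nonabelian Frobenius conditions.
Theorem~\ref{thm:patterns} supplies such conditions for products of two
primes. Its use of a factorization in $\Z[i]$ to reach a system of linear
forms comes from Frantzikinakis and Host \cite{FH} and from \cite{GS,AW}.
Its quantitative inputs are due to Leng \cite{Leng} and to Leng, Sah and
Sawhney \cite{LSS}.

With varying $j$-invariant, Zywina \cite{Zyw} obtains every exact rank up to
four over any number field. Savoie \cite{Sav} obtains ranks four and six
with $j=1728$ over $\Q(i)$. Over $\Q$, Achenjang and Woo construct quadratic
twists of rank two and raise the problem of rank three for quadratic twists.
At rank zero over the CM field, the preprint \cite{Cyc} realizes $A\oplus A$
for every finite abelian $3$-group $A$.

Sections~\ref{sec:descent} and~\ref{sec:points} treat the descent and the
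rational points, and Section~\ref{sec:pairing} treats the pairing.
Section~\ref{sec:analytic} contains the analytic argument. The two theorems
are proved in Section~\ref{sec:counting}, and Section~\ref{sec:cm} passes to
the CM field.

\section{Preliminaries}\label{sec:prelim}

\subsection{Models and Kummer classes}
Put $K=\Q(\zeta_3)$. The words \emph{split} and \emph{inert} always refer to
$K$. Cubic characters take values in the additive group $\F_3$, and $\chi_9$
is the one modulo nine with $\chi_9(4)=1$.

The kernel of $\phi$ is $\mu_3$, and that of $\widehat\phi$ is generated by
$T=(0,4k)$. The substitution $U=4k/v$, $V=4k(2u+v)/v$ identifies $A_k$ with
$uv(u+v)=k$. The Kummer map $\delta\colon A_k(\Q)\to U_k$ satisfies
\cite[Sec.~3]{WZ}
\begin{equation}\label{eq:kummer}
 \delta(-T)=[k],\qquad \delta(u,v)=[ku/v].
\end{equation}
Its image lies in the radical of $\Theta_k$, and its cokernel is
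$\Sha(E_k/\Q)[\phi]$.

\subsection{Gowers norms and nilsequences}\label{sec:nil}
Let $N$ be large, $\cL=\log N$ and $[N]=\Z\cap[1,N]$. For $s\ge2$, the
quantity $\|F\|_{U^s[N]}^{2^s}$ is the average of
$\prod_{\epsilon\in\{0,1\}^s}F(x+\epsilon\cdot\mathbf h)$ over the
$(x,\mathbf h)\in\Z^{s+1}$ for which all arguments lie in $[N]$. The factors
with $\epsilon$ of odd weight are conjugated. A linear phase does not change
this norm, so restriction to a residue class does not increase it.

We use the terminology of \cite[Secs.~1--2]{Leng}. In particular $G_{(\sigma)}$
is the $\sigma$th term of the lower central series, and vertical characters
refer to its last nontrivial term. Call a quantity \emph{moderate} if it is
at most $\exp((\log\cL)^{O(1)})$, and \emph{substantial} if the reciprocal
of its absolute value is moderate. A nilsequence $\Phi(g(\cdot)\Gamma)$ is
moderate if $G/\Gamma$ has bounded degree, dimension $(\log\cL)^{O(1)}$ and
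moderate complexity, and $\Phi$ has moderate Lipschitz norm. We need the
following facts, in which all given nilsequences are moderate.
\begin{enumerate}
\item[(N1)] If $|F|\le1$ and $\|F\|_{U^s[N]}$ is substantial, then $F$ has
substantial correlation on $[N]$ with a moderate nilsequence
\cite[Theorem~1.2]{LSS}.
\item[(N2)] Up to any prescribed substantial uniform error, $\Phi$ is a sum
of moderately many vertical characters with moderate frequencies and
Lipschitz norms \cite[Appendix~A]{Leng}.
\item[(N3)] Let $G$ have step $\sigma\ge1$, let $\Phi$ have moderate vertical
frequency $\xi\ne0$, and let $g$ be polynomial on $\Z^4$. Suppose that
$\Phi(g(\cdot)\Gamma)$ has substantial average on a box $\prod_j[N_j]$ with
all $N_j\ge\exp(\cL^{1/2})$. Then there are at most $\dim G$ horizontal
characters $\eta$ of moderate size, with $\eta\circ g$ of moderate smoothness
norm on the box, whose common kernel $G'$ satisfies $\xi(G'_{(\sigma)})=0$
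\cite[Theorem~4]{Leng}.
\item[(N4)] Let $G'$ be the common kernel of horizontal characters $\eta$ of
moderate size with $\|\eta\circ g\|_{C^\infty[N']}$ moderate. Then
$g=\varepsilon g'\gamma$, where $g'$ is polynomial with values in $G'$,
$\varepsilon$ is $(R,N')$-smooth for a moderate $R$, and $\gamma\Gamma$ has
moderate period \cite[Appendix~A]{Leng}.
\end{enumerate}
Moderateness is preserved by bounded products, by passage to rational
subgroups and quotients of moderate height, and by translation of $\Phi$ by
elements with moderate coordinates \cite[Appendix~B]{Leng},
\cite[Sec.~3]{LSS}.

\subsection{Rational and Gaussian primes}
Let $\Lambda$ be the von Mangoldt function and put
$\nu_w(x)=\prod_{p\le w}\frac p{p-1}1_{p\nmid x}$. With
$w_N=\exp((\log N)^{1/10})$, one has for all fixed $s$ and $A$
\begin{equation}\label{eq:leng}
 \|\Lambda-\nu_{w_N}\|_{U^s[N]}\ll\cL^{-A}.
\end{equation}
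This is the estimate of \cite[Sec.~5]{Leng}, with the exceptional character
removed by \cite[Sec.~2]{TT} and Siegel's theorem.

We also use Mitsui's theorem \cite{Mit} for $\Z[i]$. Let $q\le(\log S)^A$,
let $\beta_0$ be prime to $q$, and let $I$ be an arc. The number of prime
elements $\beta\equiv\beta_0\pmod q$ with $|\beta|\le S$ and $\arg\beta\in I$ is
\begin{equation}\label{eq:mitsui}
 \frac{2|I|}{\pi}\,\frac{\operatorname{Li}(S^2)}{\#(\Z[i]/q)^\times}
 +O_A\bigl(S^2\exp(-c\sqrt{\log S})\bigr).
\end{equation}

\section{Isogeny descent and a criterion for the three-primary group}
\label{sec:descent}

Let $k>1$ be odd and squarefree with $k\equiv\pm1\pmod9$. Define a matrix
$\mathcal M_k$ over $\F_3$ with one column for each prime $\ell\mid k$. It has
a row at $3$, with entries $\chi_9(\ell)$. It also has a row at each split
$p\mid k$, with entries $\chi_p(\ell)$ for $\ell\ne p$ and $-\chi_p(k/p)$ for
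$\ell=p$. Here $\chi_p$ is either nonzero cubic character modulo $p$.

\begin{proposition}\label{prop:descent}
Taking exponents identifies $U_k$ with $\ker\mathcal M_k$, and
$V_k\simeq\ker\mathcal M_k^{\mathsf T}$.
\end{proposition}

\begin{proof}
For $k\equiv1\pmod9$ this is \cite[Proposition~3.1]{WZ}. The congruence is
used there only to show that the local Kummer image in
$\Q_3^\times/\Q_3^{\times3}$ is trivial. That image depends only on the cube
class of $k$ in $\Q_3$, which is also trivial when $k\equiv-1\pmod9$.
\end{proof}

The next lemma is the argument of \cite[Sec.~4]{WZ} at an arbitrary rank.

\begin{lemma}\label{lem:criterion}
Suppose that $V_k=0$ and $U_k=W\oplus U'$, where $W\subset\delta(A_k(\Q))$
has dimension $r+1$ and $\Theta_k$ is nondegenerate on $U'$. Then $E_k(\Q)$
has rank $r$, $\Sha(E_k/\Q)[3^\infty]\simeq U'$ and
$\Sha(A_k/\Q)[3^\infty]=0$.
\end{lemma}

\begin{proof}
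The radical of $\Theta_k$ is $W$, so $\delta(A_k(\Q))=W$. The two isogeny
kernels have one and three rational points, whence
\[
 3^{1+\rank E_k(\Q)}
 =[A_k(\Q):\phi E_k(\Q)]\,[E_k(\Q):\widehat\phi A_k(\Q)]=3^{r+1}.
\]
As $V_k=0$, the map $\widehat\phi$ is injective on $\Sha(A_k/\Q)$. Therefore
$\Sha(E_k/\Q)[3]=\Sha(E_k/\Q)[\phi]\simeq U'$, and the pairing is
nondegenerate on this group. A multiple of three is orthogonal to it, so no
element has order nine. For $y\in\Sha(A_k/\Q)[3^\infty]$ and
$x\in\Sha(E_k/\Q)[\phi]$ we have
$\langle\widehat\phi y,x\rangle=\langle y,\phi x\rangle=0$. Hence
$\widehat\phi y=0$ and $y=0$.
\end{proof}

\section{Rational points and fixed Selmer classes on two binary forms}
\label{sec:points}

\subsection{Independent rational points}
Let $F_3$ be the form \eqref{eq:F3}, and let $F_2=xy(y^2+x^2)(y^2-x^2)$. Write
\[
 F_r=Q\,L_1\cdots L_n,\qquad Q=y^2+b^2x^2,\qquad L_1=x,
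\]
where each of $L_2,\ldots,L_n$ has the shape $y+cx$. Thus $(n,b)=(4,1)$ for
$r=2$ and $(n,b)=(10,35)$ for $r=3$. In both cases $n\equiv1\pmod3$.

\begin{proposition}\label{prop:points}
There are $r$ pairs of forms $(u,v)$ such that $uv(u+v)/F_r$ is a nonzero
rational cube, and such that the exponent vectors of $F_r$ and of the $r$
quotients $u/v$ on $Q,L_1,\ldots,L_n$ are independent modulo three.
\end{proposition}

\begin{proof}
The substitution $x\mapsto-x$ negates $F_r$, so it carries one such pair to
another. For $r=2$ use $y(y-x)+x(y+x)=Q$ and its image. The two quotients
have exponents $(0,1,1)$ and $(0,1,-1)$ on $Q,y,y-x$, while $F_2$ has
$(1,1,1)$.

For $r=3$ use
\begin{align*}
 y(y^2-7^2x^2)(y-25x)+x(y^2-175^2x^2)(y+49x)&=Q\,(y+25x)(y-49x),\\
 y(y^2-49^2x^2)(y-175x)+7^3x(y^2-25^2x^2)(y+7x)&=Q\,(y-7x)(y+175x).
\end{align*}
Both sides of the first identity equal $y^4-24xy^3-29400x^3y-35^4x^4$. Both
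sides of the second equal $y^4+168xy^3+205800x^3y-35^4x^4$. The products of
the three terms are $F_3$ and $7^3F_3$. Let $u,v$ be the two summands on the
left. Four of the exponents are as follows.
\[
\begin{array}{l|rrrr}
 &Q&y+7x&y-7x&y+25x\\ \hline
 F_3&1&1&1&1\\
 \text{first identity}&0&1&1&0\\
 \text{its image under }x\mapsto-x&0&1&1&1\\
 \text{second identity}&0&-1&0&-1
\end{array}
\]
The determinant is $-1$.
\end{proof}

These identities come from the quadric surface $\sum_{j=1}^4s_j=0$,
$\sum_{j=1}^4s_j^2=4w^2$, on which
$\prod_{l\ne j}(w+s_l)+\prod_{l\ne j}(w-s_l)=2w(s_j^2-w^2)$. Up to cubes,
$F_3$ is the restriction of $2w\prod_j(w^2-s_j^2)$ to a conic that meets all
eight planes $w=\pm s_j$ in rational points.

Put $\theta_l=L_l(1,-bi)\in\Z[i]$, so that $\theta_1=1$.

\begin{lemma}\label{lem:theta}
The $\theta_l$ span a subspace of $\Q(i)^\times/\Q(i)^{\times3}$ of
dimension $n-1-r$. It is supported above $2,5,7,13,37$.
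\end{lemma}

\begin{proof}
Units are cubes. For $r=2$ the span is generated by $1+i$. For $r=3$ the
numbers $\theta_2,\ldots,\theta_{10}$ are, up to units,
\[
 35,\quad 7(1\pm5i),\quad 35(1\pm5i),\quad 5(5\pm7i),\quad 7(5\pm7i).
\]
Their span is generated by $5,7,1\pm5i,5\pm7i$. The last four have norms
$26,26,74,74$ and four different odd prime factors, so the six generators
are independent.
\end{proof}

Fix a basis of this span consisting of some of the $\theta_l$, and label it
$\vartheta_l$ for $n<l<2n-r$.

\subsection{Auxiliary primes and moving primes}\label{sec:family}

\begin{lemma}\label{lem:aux}
There are distinct primes $\ell_0,\ldots,\ell_{2n-1}>37$, not dividing $D$,
with $\ell_j\equiv-1\pmod9$ for $j\ge2n-r$ and with the following properties
for $j<2n-r$.
\begin{enumerate}
\item $\ell_j=\lambda_j\bar\lambda_j\equiv1\pmod{36}$ with
$\lambda_j\in\Z[i]$, and every other prime factor of
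$D\ell_0\cdots\ell_{2n-1}$ is a cube modulo $\ell_j$.
\item A nonzero cubic character $\chi_{\ell_j}$ of
$(\Z[i]/\lambda_j)^\times=\F_{\ell_j}^\times$ satisfies
$\chi_{\ell_j}(\vartheta_l)=\delta_{jl}$ for all $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $r$ inert primes first, and then the split ones in order. The
$\vartheta_l$, the $q_l$ and the primes already chosen are independent modulo
cubes in $\Q(i)$. They remain so in $\Q(\zeta_{36\ell_0\cdots\ell_{j-1}})$,
because a pure cubic extension of $\Q(i)$ is not Galois. By Kummer theory and
Chebotarev's theorem, infinitely many primes of degree one in this cyclotomic
field give them any prescribed cubic residue symbols. Take $\lambda_j$ below
a suitable one. Since $\ell_j\equiv1$ modulo the earlier split primes, it is
a cube modulo each of them.
\end{proof}

Set
\[
 \lambda=\prod_{j<2n-r}\lambda_j,\qquad d=210^3D\prod_{j\ge2n-r}\ell_j,
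 \qquad f=9|\lambda|^2,\qquad M=bd^2|\lambda|^2 .
\]
For $\omega\in\Z[i]$ define rational numbers $x,y$ and linear forms $\psi_l$ by
\[
 y+bxi=\lambda\omega,\qquad \psi_1(\omega)=x/d,\qquad
 \psi_l(\omega)=L_l(x,y)\quad(2\le l\le n).
\]

We restrict $\omega$ to an invertible class $\omega_0$ modulo $M$, chosen as
follows. Take an integer $y_0\equiv4\pmod9$ prime to $d$, and require
$\lambda\omega\equiv y_0(1+bdi)\pmod{bd^2}$. Then every $\psi_l(\omega)$ is an
integer congruent to $y_0$ modulo $d$, and
\begin{equation}\label{eq:mod9}
 \psi_l(\omega)\equiv4,\qquad |\omega|^2\equiv7\pmod9 .
\end{equation}
Modulo $\lambda_j$ we have $y\equiv-bxi$ and
$2bxi\equiv-\overline{\lambda\omega}$. The nonzero residues of $\bar\omega$
and $\omega$ modulo $\lambda_j$ may be chosen independently. Use the first to
make $x\equiv1$, so that $L_l(x,y)\equiv\theta_l$. Use the second to make
$|\omega|^2\prod_l\psi_l(\omega)\equiv1$. As $d$ is a cube modulo $\ell_j$,
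this gives
\begin{equation}\label{eq:modell}
 \chi_{\ell_j}(\psi_l(\omega))=\chi_{\ell_j}(\theta_l),\qquad
 \chi_{\ell_j}(|\omega|^2)=-\sum_{l=1}^n\chi_{\ell_j}(\theta_l)
 \qquad(j<2n-r).
\end{equation}
On the class $\omega_0$, each $\psi_l$ is prime to $M$ and constant modulo $f$.

\begin{definition}\label{def:admissible}
An element $\omega\equiv\omega_0\pmod M$ is \emph{admissible} if
$|\omega|^2=a_0p_0$ and $\psi_l(\omega)=a_lp_l$ for $1\le l\le n$, where the
$2n+2$ \emph{moving primes} $a_l,p_l$ are distinct and satisfy these conditions.
\begin{enumerate}
\item $a_0\equiv-1$ and $a_1\equiv\cdots\equiv a_n\equiv1\pmod9$, and
$\chi_{\ell_j}(a_l)=\delta_{jl}$ for $j<2n-r$ and $0\le l\le n$.
\item List $a_1,p_1,\ldots,a_n,p_n$ as $\pi_0,\ldots,\pi_{2n-1}$. Then
$\ell_j$ is a noncube modulo $\pi_j$, and all other prime factors of
$D\ell_0\cdots\ell_{2n-1}$ are cubes modulo $\pi_j$.
\end{enumerate}
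Its parameter is $k=D\ell_0\cdots\ell_{2n-1}\prod_{l=0}^na_lp_l$.
\end{definition}

By \eqref{eq:mod9} the $\pi_j$ are split, while $a_0$ and $p_0$ are inert. The
product of the moving primes is $4^{n+2}\equiv1$ modulo nine. So $k$ is odd and
squarefree, $k\equiv(-1)^r\pmod9$, and $F_r(x,y)=210^3k$.

\begin{proposition}\label{prop:selmer}
For the parameter $k$ of an admissible element, $V_k=0$ and
$U_k=W_k\oplus\langle[q_1],\ldots,[q_{2m}]\rangle$, where
$W_k\subset\delta(A_k(\Q))$ has dimension $r+1$.
\end{proposition}

\begin{proof}
Group the columns as the $q_j$, the $\ell_j$ and the moving primes. Put the
rows at $3$ and at the split $\ell_j$ above the rows at the $\pi_j$. By
Lemma~\ref{lem:aux} and \eqref{eq:modell}, the upper rows vanish in the first
two groups of columns, diagonal entries included. With suitable signs for the
$\chi_{\pi_j}$, condition (2) gives
\[
 \mathcal M_k=\begin{pmatrix}0&0&R\\0&I_{2n}&*\end{pmatrix},
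\]
where $R$ has $2n-r+1$ rows and $2n+2$ columns.

We compute $\ker R$. For $0\le j\le n$ the character $\chi_{\ell_j}$ kills
every $\theta_l$, and hence every $a_lp_l$. By condition (1), its row says
that the exponents of $a_j$ and $p_j$ have a common value $e_j$. By
\eqref{eq:mod9} and \eqref{eq:modell}, the other rows then read
\[
 \sum_{l=1}^n(e_l-e_0)=0,\qquad
 \sum_{l=1}^n(e_l-e_0)\chi_{\ell_j}(\theta_l)=0\quad(n<j<2n-r).
\]
The last $n-1-r$ equations are independent by Lemma~\ref{lem:aux}, and $e_1$
occurs only in the first. Thus $\dim\ker R=r+1$, and $R$ has full row rank.
The same holds for $\mathcal M_k$, whatever the block $*$ may be.
Proposition~\ref{prop:descent} gives $V_k=0$ and $\dim U_k=2m+r+1$.

After scaling, the pairs of Proposition~\ref{prop:points} are rational points
on $uv(u+v)=k$. Let $W_k$ be spanned by their Kummer classes and by $[k]$. By
\eqref{eq:kummer} and that proposition, the valuations of these $r+1$
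classes at $p_0,\ldots,p_n$ are independent. The classes $[q_j]$ lie in $U_k$
and have valuation zero at those primes. They therefore complete a basis.
\end{proof}

\section{The governing field and the Cassels--Tate pairing}\label{sec:pairing}

\subsection{Two fixed extensions}
Let $x_j$ be the Kummer cocycle of the real cube root of $q_j$. Cup products
of $\mu_3$-valued cochains use the pairing
$(\zeta_3^s,\zeta_3^t)\mapsto st\in\F_3$. We quote the following
construction, in which $H=K$ when $m=0$.

\begin{lemma}[{\cite[Lemma~6.1]{WZ}}]\label{lem:governing}
There is a finite Galois extension $H/\Q$ containing
$K_D=K(\sqrt[3]{q_1},\ldots,\sqrt[3]{q_{2m}})$, unramified at the primes not
dividing $3D$, and there are cochains $h_{jl}\colon\Gal(H/\Q)\to\F_3$ with
$dh_{jl}=x_j\smile x_l$ for $j<l$. The group $Z=\Gal(H/K_D)$ is central in
$\Gal(H/\Q)$ and is the commutator subgroup of $\Gal(H/K)$. The $h_{jl}$
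restrict to an isomorphism $Z\simeq\F_3^{\binom{2m}2}$.
\end{lemma}

Put $H^*=H(\sqrt[3]{\ell_0},\ldots,\sqrt[3]{\ell_{2n-1}},\zeta_f)$.

\begin{lemma}\label{lem:big}
Restriction gives
$\Gal(H^*/K)\simeq\Gal(H/K)\times\F_3^{2n}\times\Gal(\Q(\zeta_f)/K)$. The
group $\Gal(H^*/\Q)$ is supersolvable. Its commutator subgroup is a $3$-group
with fixed field $\Q(\zeta_f)$.
\end{lemma}

\begin{proof}
Distinct rational primes stay independent modulo cubes in $\Q(\zeta_f)$.
Hence the abelian extension of $K$ generated by $\zeta_f$ and the
$\sqrt[3]{\ell_j}$ has the stated group and meets $K_D$ in $K$. Since $K_D$
is the largest subfield of $H$ abelian over $K$, the product decomposition
follows. Now $Z$ is central and generated by commutators. The quotient
$\Gal(H^*/\Q(\zeta_f))/Z$ is an $\F_3$-vector space on which $\Gal(H^*/K)$ acts
trivially and complex conjugation acts by $-1$. All its subgroups are
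therefore normal, and all its elements are commutators. This proves the
remaining claims.
\end{proof}

\subsection{Comparison with the twist by $D$}
Let $p\nmid3D$ be a prime modulo which every $q_j$ is a cube. Its Frobenius
class in $\Gal(H/\Q)$ contains an element $\sigma_p$ fixing all the real roots
$\sqrt[3]{q_j}$. Choose $\sigma_p$ in terms of that class alone. If $p$ is
split, then $\sigma_p\in Z$. The next formula is proved in
\cite[Lemma~6.2 and Corollary~6.3]{WZ} for certain products of six primes. We
give their argument in the generality needed here.

\begin{lemma}\label{lem:variation}
Let $m\ge1$. Let $t\equiv\pm1\pmod9$ be positive, squarefree and prime to $6D$,
and suppose that every $q_j$ is a cube modulo every prime factor of $t$. For
$k=Dt$ and $j<l$,
\[
 \Theta_k([q_j],[q_l])=\Theta_D([q_j],[q_l])
   \pm\sum_{p\mid t}h_{jl}(\sigma_p),
\]
with a sign independent of $t,j,l$.
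\end{lemma}

\begin{proof}
Proposition~\ref{prop:descent} puts the $[q_j]$ in $U_D\cap U_k$. Recall how
the pairing is computed from $0\to\F_3\to A_k[3]\to\mu_3\to0$, where $1$ maps
to $T$ \cite{vBF,MS}. Lift $x_j$ to a cochain $\tilde x$ with values in
$A_k[3]$. Choose a $2$-cochain $e$ with values in $\overline\Q^\times$ and
$de=d\tilde x\smile x_l$. At each place $v$, lift $x_j$ to a local cocycle
$x_v$ whose class is in the Kummer image of $A_k(\Q_v)$. Up to a fixed sign,
the pairing is
\[
 \sum_v\operatorname{inv}_v\bigl((\tilde x-x_v)\smile x_l-e\bigr)
 \in\tfrac13\Z/\Z\simeq\F_3 .
\]
The decomposition groups may be chosen freely.

Let $\tau$ be the real cube root of $t$, with Kummer cocycle $a$. Identify
$A_D[3]$ with $A_k[3]$ by $(U,V)\mapsto(\tau^2U,tV)$, which respects $T$ and
the Weil pairing. The two actions of a Galois element $\sigma$ differ by the
complex multiplication $a(\sigma)^2$. The endomorphism $\zeta_3-1$ kills $T$
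and maps $A_D[3]$ onto $\langle T\rangle$. So the two coboundaries satisfy
$d_k\tilde x=d_D\tilde x+\epsilon\,a\smile x_j$ for a fixed sign $\epsilon$,
and we may take $e_k=e_D-\epsilon\,a\smile h_{jl}$. The local cocycles for $k$
and $D$ then differ by
\begin{equation}\label{eq:local}
 (x_{v,D}-x_{v,k})\smile x_l+\epsilon\,a\smile h_{jl}.
\end{equation}

If $v\mid3D\infty$, then $t$ is a cube in $\Q_v$. Choose the embedding with
$\tau\in\Q_v$. Then $a$ vanishes locally and we may take $x_{v,D}=x_{v,k}$, so
\eqref{eq:local} is zero. If $v\nmid3k\infty$, both curves have good
reduction. Then \eqref{eq:local} is a $\mu_3$-valued cocycle inflated from the
unramified quotient $\widehat\Z$, and its invariant is zero. If $v=p$ divides
$t$, choose the embedding with Frobenius $\sigma_p$ in $H$. Then $x_j$ and
$x_l$ vanish locally, and $h_{jl}$ restricts to an unramified character. By
local reciprocity the invariant of \eqref{eq:local} is
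$v_p(t)h_{jl}(\sigma_p)/3$, up to a fixed sign.
\end{proof}

\section{Frobenius conditions for linear forms and a Gaussian norm}
\label{sec:analytic}

The notation in this section is independent of Sections~\ref{sec:points}
and~\ref{sec:pairing}. Fix positive integers $f\mid M$ and a finite Galois
extension $H^*/\Q$. Assume that its group $\mathcal G$ is supersolvable, and
that the commutator subgroup $\mathcal G'$ has odd order and fixed field
$\Q(\zeta_f)$. Fix $\alpha_0,\beta_0\in\Z[i]$ prime to $M$. Let
$\psi_1,\ldots,\psi_n\colon\Z[i]\to M^{-1}\Z$ be pairwise nonproportional linear
forms, with $n\ge2$, subject to three conditions.
\begin{enumerate}
\item[(H1)] They are all positive at some point.
\item[(H2)] On $\alpha_0\beta_0+M\Z[i]$, each $\psi_l$ takes integer values
that are prime to $M$ and lie in one class $c_l$ modulo $f$.
\item[(H3)] For each prime $p\nmid M$, some unit of $\Z[i]/p$ is a zero of none
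of the $\psi_l$.
\end{enumerate}
Implied constants may depend on all these data.

\begin{theorem}\label{thm:patterns}
For every large $N$ there are conjugacy classes $\cC_0,\cC_0'$ of $\mathcal G$
with the following property. For $1\le l\le n$, let $\cC_l,\cC_l'$ be any
conjugacy classes whose images in $(\Z/f\Z)^\times$ have product $c_l$. Then
there are $\gg N^2/(\log N)^{n+1}$ elements $\omega=\alpha\beta$, with
$\alpha\equiv\alpha_0$ and $\beta\equiv\beta_0\pmod M$, such that
\[
 |\alpha|^2=a_0,\qquad |\beta|^2=p_0,\qquad
 \psi_l(\omega)=a_lp_l\le N\quad(1\le l\le n).
\]
Here the $a_l,p_l$ with $0\le l\le n$ are $2n+2$ distinct unramified primes with
Frobenius classes $\cC_l,\cC_l'$.
\end{theorem}

\subsection{Gowers norms of a convolution}
Put $Y=\exp(\cL^{1/2})$, and write $*$ for Dirichlet convolution.

\begin{lemma}\label{lem:convolution}
Fix $s\ge2$ and $A>0$. Let $|u|\le1$ be supported on the primes in $[Y,Y^2]$,
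and let $v\ll\cL$ on $[N]$.
\begin{enumerate}
\item[(a)] $\|u*v\|_{U^s[N]}^{2^s}\ll
\cL^{2^{s+1}}\max_{Y\le a\le Y^2}\|v\|_{U^s[N/a]}$.
\item[(b)] If $\|u*v\|_{U^s[N]}\ge\cL^{-A}$, there are $N_2\in[N^{1/2},N]$ and
an arithmetic progression $I\subset[N_2]$ such that $N_2^{-1}\sum_{b\in I}v(b)$
is substantial.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F=(u*v)1_{[N]}$, so that $F\ll\cL^2$.

(a) In the sum over $(x,\mathbf h)$ defining the norm, expand
$F(x)=\sum_{ab=x}u(a)v(b)$ at the vertex $\epsilon=0$. For fixed $a$ write
$\mathbf h=\mathbf h_0+a\mathbf h'$ with $\mathbf h_0\in[a]^s$. The sum over
$(b,\mathbf h')$ is a Gowers inner product of $v1_{[N/a]}$ with the $2^s-1$
functions $b\mapsto F(ab+\epsilon\cdot\mathbf h_0)$. These are supported on
intervals of length $O(N/a)$. The Gowers--Cauchy--Schwarz inequality bounds
that sum by $O(\cL^{2^{s+1}}(N/a)^{s+1}\|v\|_{U^s[N/a]})$. Now sum over
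$\mathbf h_0$ and $a$, using $\sum_a|u(a)|/a\ll1$.

(b) This is a bilinear argument of the type in \cite{GT2}, run with the step
reduction of \cite{Leng}; compare \cite{Ter}. By (N1), $F$ has substantial
correlation with a moderate nilsequence. Restrict $a$ to a suitable dyadic
range $(N_1/2,N_1]$ with $N_1\ge Y$, and put $N_2=\lceil2N/N_1\rceil$. Cut this
range into moderately many short intervals. On each of them the condition
$ab\le N$ can be replaced by a condition on $b$ alone, with negligible total
error. After restricting $u,v$ to intervals and rescaling, we have
$|u|,|v|\le1$ and
\begin{equation}\label{eq:bilinear}
 \frac1{N_1N_2}\sum_{a\in[N_1],\,b\in[N_2]}u(a)v(b)\Phi(g(ab)\Gamma)
 \quad\text{is substantial.}
\end{equation}
We show that the step $\sigma$ of $G$ can be lowered, at the price of
restricting $u$ and $v$ to progressions. After boundedly many rounds $G$ is
trivial and $\Phi$ is constant, which proves (b).

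By (N2) we may assume that $\Phi$ has a moderate vertical frequency $\xi$. If
$\xi=0$, pass to $G/G_{(\sigma)}$. Otherwise two applications of
Cauchy--Schwarz show that
\[
 \Phi(g(ab)\Gamma)\,\overline{\Phi(g(a'b)\Gamma)}\,
 \overline{\Phi(g(ab')\Gamma)}\,\Phi(g(a'b')\Gamma)
\]
has substantial average on $[N_1]^2\times[N_2]^2$. This is a nilsequence on
$G^4$ for the filtration $(G_{\lceil j/2\rceil}^4)_j$, and its vertical
frequency is $(\xi,-\xi,-\xi,\xi)$. Apply (N3), and let $\eta$ run over the
restrictions of the resulting characters to the first factor of $G^4$. Their
common kernel $G'$ is normal in $G$. The group $G'\times1\times1\times1$ lies
in the kernel given by (N3), so $\xi(G'_{(\sigma)})=0$.

Setting $a'=b'=0$ shows that $\eta(g(ab))$ has moderate smoothness norm on
$[N_1]\times[N_2]$. Write $\eta(g(x))=\sum_jt_jx^j$. The coefficient $t_j$ of
$a^jb^j$ is a bounded rational combination of the coefficients of
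$\binom a{j_1}\binom b{j_2}$ with $j_1,j_2\ge j$. Hence
$(N_1N_2)^j\|Ct_j\|_{\mathbb R/\Z}$ is moderate for $j\ge1$ and some bounded
integer $C\ge1$. So (N4) applies to the characters $C\eta$ on $[N_1N_2]$, and
gives $g=\varepsilon g'\gamma$ with $g'$ in $G'$.

Partition $[N_1]$ and $[N_2]$ into moderately many progressions. We can do so
in such a way that, on each product of two of them, $\gamma(ab)\Gamma$ is a
constant $\gamma_0\Gamma$ and $\varepsilon(ab)$ may be replaced by a constant
$\varepsilon_0$ with negligible error. Both constants can be taken with
moderate coordinates. On one of these products \eqref{eq:bilinear} holds for
the function $z\mapsto\Phi(\varepsilon_0\gamma_0z)$ on $G'/(G'\cap\Gamma)$ and
the sequence $\gamma_0^{-1}g'\gamma_0$. This function is invariant under
$G'_{(\sigma)}$, which is central in $G$ and killed by $\xi$. It descends to
the nilmanifold of $G'/G'_{(\sigma)}$, whose step is less than $\sigma$.
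\end{proof}

\subsection{Products of two Chebotarev primes}
Let $\cC,\cC'$ be conjugacy classes of $\mathcal G$, and let $c$ be the product
of their images in $(\Z/f\Z)^\times$. Write $1_c$ for the indicator of this
residue class. Let $u$ be the indicator of the primes in $[Y,Y^2]$ of class
$\cC$. Let $v$ equal $\log p$ at the primes $p$ of class $\cC'$ and vanish
elsewhere. Put $\Pi_{\cC,\cC'}=u*v$.

\begin{proposition}\label{prop:uniform}
Given $s$ and $A$, there is $C>0$ such that, for $w=\cL^C$ and some
$\kappa\asymp1$,
\[
 \|\Pi_{\cC,\cC'}-\kappa1_c\nu_w\|_{U^s[N]}\ll\cL^{-A}.
\]
\end{proposition}

\begin{proof}
Let $c'$ be the image of $\cC'$ modulo $f$, and put $\rho=|\cC'|/|\mathcal G'|$.
The indicator of $\cC'$ is $\rho1_{c'}$ plus a combination of irreducible
characters of degree greater than one. Let $\Lambda'$ be the restriction of
$\Lambda$ to the unramified primes. Then
\[
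 v=v_1+\rho1_{c'}(\Lambda'-\nu_w)+\rho1_{c'}\nu_w,
\]
where $v_1$ is a combination of the functions
$\chi(\operatorname{Frob}_p)\Lambda'(p)$ with $\chi(1)>1$. We convolve each term
with $u$.

\emph{The first term.} Since $\mathcal G$ is supersolvable, $\chi$ is induced
from a linear character $\varphi$ of a subgroup $\mathcal J$. For a Dirichlet
character $\vartheta$, the $L$-function of $\chi\otimes\vartheta$ is then that
of the Hecke character $\varphi\vartheta$ of the fixed field of $\mathcal J$.
This character is not real. Otherwise $\varphi^2$, and so $\varphi$, would be
trivial on the odd-order group $\mathcal J\cap\mathcal G'$. Then $\chi$ would
have nonzero $\mathcal G'$-invariants, and would be linear. There is thus no
pole and no exceptional zero. The classical zero-free region
\cite[Theorems~5.13 and~5.35]{IK} gives
\[
 \sum_{p\le N'}\chi(\operatorname{Frob}_p)\vartheta(p)\Lambda'(p)
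 \ll N_2\exp(-\cL^{1/3})
\]
for $N'\le N_2$, $N^{1/2}\le N_2\le N$ and $\vartheta$ of moderate modulus. A
progression as in Lemma~\ref{lem:convolution}(b) has moderate common
difference, so none exists for $v_1$. Hence $\|u*v_1\|_{U^s[N]}<\cL^{-A}$ for
large $N$.

\emph{A sieve estimate.} Choose $w_\epsilon\in\{w,w_N\}$ for each
$\epsilon\in\{0,1\}^s$. Let $R\le\exp(\cL^{2/3})$ have no prime factor up to
$w_N$. Let $P$ be a function of $(x,\mathbf h)$ modulo $R$ with $|P|\le1$ and
mean $\overline P$. Apply the fundamental lemma of the sieve
\cite[Lemma~6.3]{IK}, with level a small power of $N$, in each class modulo $R$.
For the average $\mathbb E$ defining the Gowers norm this gives
\begin{equation}\label{eq:sieve}
 \mathbb E\,P(x,\mathbf h)\prod_\epsilon\nu_{w_\epsilon}(x+\epsilon\cdot\mathbf h)
 =\overline P\prod_p\mathfrak s_p+O\bigl(\exp(-\cL^{3/4})\bigr).
\end{equation}
Here $\mathfrak s_p$ is the mean modulo $p$ of
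$\prod_{\epsilon:\,w_\epsilon\ge p}\frac p{p-1}1_{p\nmid x+\epsilon\cdot\mathbf h}$.
The forms $x+\epsilon\cdot\mathbf h$ are pairwise independent modulo $p$, so
$\mathfrak s_p=1+O(p^{-2})$.

\emph{The second term.} Expand $\|\nu_{w_N}-\nu_w\|_{U^s[N]}^{2^s}$ and use
\eqref{eq:sieve} with $P=1$. The factors with $p\le w$ are common to all terms,
so the alternating sum is $O(1/w)$. The same holds with $N/a$ in place of $N$
for $a\le Y^2$. The difference $\Lambda-\Lambda'$ is negligible. By
\eqref{eq:leng} and Lemma~\ref{lem:convolution}(a), the second term contributes
$O(\cL^{-A})$ once $C$ is large.

\emph{The third term.} The primes in the support of $u$ exceed $w$ and lie in
one class modulo $f$. Therefore
\[
 \bigl(u*1_{c'}\nu_w\bigr)(x)=1_c(x)\nu_w(x)\sum_{a\mid x}u(a).
\]
Put $\kappa=\rho\sum_au(a)/a$, which is $\asymp1$ by Chebotarev's theorem. It
remains to bound the norm of $\nu_w(x)\sum_au(a)(1_{a\mid x}-1/a)$. Its $2^s$th
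power is a sum over $\exp(O(\cL^{1/2}))$ tuples $(a_\epsilon)$ of averages
\eqref{eq:sieve}, with
\[
 P=\prod_\epsilon\bigl(1_{a_\epsilon\mid x+\epsilon\cdot\mathbf h}-1/a_\epsilon\bigr).
\]
The mean $\overline P$ factors over the distinct primes $a$ of the tuple. The
factor is zero if $a$ occurs once, and is $O(a^{-2})$ otherwise. The total is
$O(1/Y)$.
\end{proof}

\subsection{The Gaussian factor}

\begin{lemma}\label{lem:control}
Let $F_1,\ldots,F_n$ be supported on $[N]$ with $|F_l|\le1$, and let
$1\le S\le\cL^{O(1)}$. Let $\mathcal A\subset\alpha_0+M\Z[i]$ lie in the annulus
$S<|\alpha|\le2S$, and let $\mathcal B\subset\beta_0+M\Z[i]$. Then
\[
 \Bigl|\sum_{\alpha\in\mathcal A}\sum_{\beta\in\mathcal B}
  \prod_lF_l(\psi_l(\alpha\beta))\Bigr|^2
 \ll N^4\Bigl(S^{-1}+S^2\cL^2\min_l\|F_l\|_{U^{2n-1}[N]}\Bigr).
\]
\end{lemma}

\begin{proof}
Only those $\beta$ in a square of side $O(N/S)$ about the origin contribute. By
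Cauchy--Schwarz, the left side is
\[
 \ll\frac{N^2}{S^2}\sum_{\alpha,\alpha'\in\mathcal A}\Bigl|\sum_\beta
 \prod_lF_l(\psi_l(\alpha\beta))\overline{F_l(\psi_l(\alpha'\beta))}\Bigr|,
\]
where $\beta$ now runs over all points of $\beta_0+M\Z[i]$ in the square. The
$2n$ forms in $\beta$ are pairwise nonproportional unless $\alpha'/\alpha$ lies
on one of at most $n^2$ fixed real lines. There are $O(S^3)$ such pairs, and
they contribute $O(N^4/S)$.

For the other pairs, the determinants of the forms are nonzero and $O(S^2)$.
Take a prime $p\asymp N$ so large that all values of the forms on the square
lie in $(-p/4,p/4)$ and $p>4N$. The inner sum may then be computed in $\F_p^2$.
Expand the indicator of the square in additive characters, at a cost
$O(\cL^2)$. Each character can be absorbed into two of the functions without
changing their norms. The generalized von Neumann inequality for $2n$ pairwise
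independent forms on $\F_p^2$ (see \cite{GT1}) bounds each resulting sum by
$O(N^2\min_l\|F_l\|_{U^{2n-1}[N]})$. There are $O(S^4)$ pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
Put $C_1=4n+8$ and $A=6C_1$. Take $w$ from Proposition~\ref{prop:uniform} with
$s=2n-1$. Let $\alpha\equiv\alpha_0$ and $\beta\equiv\beta_0\pmod M$ run over
the elements of prime norm, with $\cL^{C_1}<|\alpha|\le\cL^{2C_1}$. We first
show that
\begin{equation}\label{eq:mainterm}
 \sum_{\alpha,\beta}\prod_l(1_{[N]}\nu_w)(\psi_l(\alpha\beta))\gg N^2/\cL .
\end{equation}
By (H1), the region where $0<\psi_l\le N$ for all $l$ contains a sector of fixed
angle and radius $\gg N$. Fix $\alpha$. By \eqref{eq:mitsui}, there are
$X_\alpha\asymp N^2/(|\alpha|^2\cL)$ elements $\beta$ with $\alpha\beta$ in this
sector; the $O(N)$ prime elements of composite norm are negligible. For each
$p\le w$ not dividing $M$, sift out those with $p\mid\prod_l\psi_l(\alpha\beta)$.

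Each form $\beta\mapsto\psi_l(\alpha\beta)$ is nonzero modulo $p$. This follows
from (H3) if $p\ne|\alpha|^2$, and from the size $O(\sqrt p)$ of its
coefficients otherwise. So the proportion of units modulo $p$ that are removed
is at most $n/(p-1)$. For small $p$ it is less than one by (H3). Apply the
fundamental lemma with level a large fixed power of $w$. The moduli are bounded
by a power of $\cL$, so \eqref{eq:mitsui} controls the remainders. At least a
constant times $X_\alpha(\log w)^{-n}$ elements survive, and by (H2) each has
weight $\asymp(\log w)^n$. Finally $\sum_\alpha|\alpha|^{-2}\gg1$, again by
\eqref{eq:mitsui}. This proves \eqref{eq:mainterm}.

By the pigeonhole principle, \eqref{eq:mainterm} survives when $|\alpha|^2$ and
$|\beta|^2$ are restricted to suitable Frobenius classes $\cC_0$ and $\cC_0'$.
This choice does not involve the other classes. By (H2) we may insert
$\kappa_l1_{c_l}$ in the $l$th factor. Now replace $\kappa_l1_{c_l}\nu_w$ by
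$\Pi_{\cC_l,\cC_l'}$, one index at a time. All these functions are $O(\cL^2)$.
Split $|\alpha|$ dyadically, and apply Lemma~\ref{lem:control} and
Proposition~\ref{prop:uniform}. The total change is
\[
 \ll N^2\cL^{2n+1}\bigl(\cL^{-C_1/2}+\cL^{2C_1+1-A/2}\bigr)\ll N^2\cL^{-3}.
\]
Each tuple $(\alpha,\beta,a_1,p_1,\ldots,a_n,p_n)$ has weight at most $\cL^n$ in
the new sum, and each $\omega=\alpha\beta$ comes from boundedly many tuples. We
obtain $\gg N^2/\cL^{n+1}$ elements $\omega$.

It remains to make the primes distinct. Discard the $O(NY^4)$ elements with
some $\psi_l(\omega)\le Y^4$. Then $a_l\ne p_l$ for every $l$, and $a_0$ is the
only one of the primes below $Y$. A prime $p\ge Y$ that divides two of
$|\omega|^2,\psi_1(\omega),\ldots,\psi_n(\omega)$ must divide $\omega$, because
the resultants of these forms are fixed and nonzero. This excludes only
$O(N^2/Y)$ further elements.
\end{proof}

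\section{Prescribing the matrix and counting the twists}\label{sec:counting}

\subsection{An arbitrary alternating matrix}
\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Take $f,M,\omega_0$ and the $\psi_l$ from Section~\ref{sec:family}, and $H^*$
from Lemma~\ref{lem:big}. Choose invertible residues
$\bar a_0,\ldots,\bar a_n$ modulo $f$ that satisfy condition (1) of
Definition~\ref{def:admissible}. Since $f$ is odd, the norm from
$(\Z[i]/f)^\times$ to $(\Z/f\Z)^\times$ is onto. So there are
$\alpha_0,\beta_0$ prime to $M$ with $|\alpha_0|^2\equiv\bar a_0\pmod f$ and
$\alpha_0\beta_0\equiv\omega_0\pmod M$.

Condition (H1) holds where $y>175x>0$, and (H2) was arranged in
Section~\ref{sec:family}. A prime $p\nmid M$ is at least $11$, and
$\omega\mapsto(x,y)$ is invertible modulo $p$. On $\mathbf P^1(\F_p)$ the form
$F_r$ has at most twelve zeros, and at most ten when $p=11$. In either case
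some point is not a zero, which gives (H3).

Let $N$ be large, and take $\cC_0,\cC_0'$ from Theorem~\ref{thm:patterns}. They
determine $\sigma_{a_0}$ and $\sigma_{p_0}$. In the coordinates of
Lemma~\ref{lem:big}, give $\pi_j$ the class of $(z_j,\mathbf e_j,\bar\pi_j)$.
Here $z_j\in Z$, the vector $\mathbf e_j$ is the unit vector at $\ell_j$, and
$\bar\pi_j$ is $\bar a_l$ if $\pi_j=a_l$ and $c_l/\bar a_l$ if $\pi_j=p_l$.
These residues are $1$ modulo three, so they fix $K$. Every element $\omega$
supplied by the theorem is then admissible, and
Proposition~\ref{prop:selmer} gives the required Selmer groups.

Lemma~\ref{lem:variation} applies with $t=k/D$. In its sum, the terms at the
$\ell_j$, at $a_0$ and at $p_0$ are already fixed, while $\sigma_{\pi_j}=z_j$.
Put $z_j=1$ for $j\ge1$. By Lemma~\ref{lem:governing}, exactly one choice of
$z_0$ makes the matrix $(\Theta_k([q_j],[q_l]))$ equal to $B$. For $m=0$ there
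is nothing to arrange.

We have found $\gg_D N^2/(\log N)^{n+1}$ elements $\omega$, with parameters
$k\ll_D N^{n+2}$. Each $k$ arises at most $(2n+2)!$ times, since a labelling of
its moving primes determines $\psi_1(\omega)$ and $\psi_2(\omega)$. Take $N$ to
be a small constant multiple of $X^{1/(n+2)}$. The number of parameters is then
$\gg_D X^{2/(n+2)}/(\log X)^{n+1}$, where $n=4$ for $r=2$ and $n=10$ for $r=3$.
\end{proof}

\subsection{An invertible matrix}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:realization} with an invertible alternating matrix $B$.
For each resulting $k$, Lemma~\ref{lem:criterion} applies with $W=W_k$ and
$U'=\langle[q_1],\ldots,[q_{2m}]\rangle$. It shows that $k\in\mathcal K_r(D)$.
\end{proof}

\section{The isogenous curve and base change to the CM field}\label{sec:cm}

\begin{corollary}
The parameters constructed in the proof of Theorem~\ref{thm:main} satisfy
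\[
 \Sha(A_k/\Q)[3^\infty]=0,\qquad \rank_\Z E_k(K)=2r,\qquad
 \Sha(E_k/K)[3^\infty]\simeq(\Z/3\Z)^{2m}.
\]
\end{corollary}

\begin{proof}
The first statement is part of Lemma~\ref{lem:criterion}. For the others we
argue as in \cite[Corollary~9.1]{WZ}. The curve $A_k$ is the quadratic twist
of $E_k$ by $-3$. Under complex conjugation, $E_k(K)\otimes\Q$ and
$\Sha(E_k/K)[3^\infty]$ therefore split into the corresponding groups of $E_k$
and $A_k$ over $\Q$. Both curves have rank $r$.
\end{proof}

\end{document}
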